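# The optimal rate in the Komlós–Major–Tusnády approximation in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$, we show that the best rate at which the uniform empirical process on $[0,1]^d$ can be approximated by a pinned Brownian sheet is exactly $n^{-1/2}(\log n)^{d-1}$. The same holds for the approximation of the $(d-1)$-variate sequential empirical process by a Kiefer process. Earlier upper bounds were larger by a power of $n$. Castelle proved the rate $n^{-1/2}(\log n)^{3/2}$ for $d=2$ and conjectured the exponent $(d+1)/2$ in general. That exponent is therefore correct for $d=3$ and incorrect for every $d\ge4$.

## 1. Introduction

Let $U_1,\dots,U_n$ be independent and uniform on $[0,1]^d$, and write $\operatorname{vol}(z)$ for the product of the coordinates of $z$. A *pinned Brownian sheet* $D$ is a continuous centred Gaussian field with covariance $\operatorname{vol}(z\wedge z')-\operatorname{vol}(z)\operatorname{vol}(z')$. For a coupling of the sample with $D$, put

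$$\mathcal E_n(z)=\sum_{i\le n}\big(\mathbf 1\{U_i\le z\}-\operatorname{vol}(z)\big),\qquad \Delta_n=\sup_{z\in[0,1]^d}\big|\mathcal E_n(z)-\sqrt n\,D(z)\big|.$$

For the sequential problem, let $Y_1,\dots,Y_n$ be independent and uniform on $[0,1]^{d-1}$. A *Kiefer process* $K$ is a continuous centred Gaussian field with covariance $(s\wedge s')(\operatorname{vol}(v\wedge v')-\operatorname{vol}(v)\operatorname{vol}(v'))$. Put

$$\Delta_n'=\sup_{0\le s\le n}\ \sup_{v\in[0,1]^{d-1}}\Big|\sum_{i\le s}\big(\mathbf 1\{Y_i\le v\}-\operatorname{vol}(v)\big)-K(s,v)\Big|.$$

### Previous results

- For $d=1$, Komlós, Major and Tusnády [KMT] obtained the optimal order $\log n$.
- For $d=2$, the bound $(\log n)^2$ is due to [KMT] for $\Delta_n'$ and to Tusnády [Tu] for $\Delta_n$ (see [CL] for a full proof). Castelle [Ca] improved both to $(\log n)^{3/2}$ and conjectured the order $(\log n)^{(d+1)/2}$ for all $d$.
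- For $d\ge3$, Massart [Ma] and Rio [Ri] bounded $\Delta_n$ by $n^{1/2-1/(2d)}$, up to logarithms. Dedecker, Merlevède and Rio [DMR] obtained $n^{1/3}$, up to logarithms, for general distributions. To my knowledge, no bound smaller than a power of $n$ was known for any $d\ge3$.
- The best lower bound for $d\ge3$ was Beck's $(\log n)^{(d-1)/2}$ [Be].

See [CMU, Appendix E.2] for a recent account.

### New results

**Theorem 1.** *Let $d\ge3$. There is $C=C(d)$ such that, for all $n\ge2$ and $x\ge\log n$, some coupling satisfies*

$$\mathbb P\big(\Delta_n>Cx(\log n)^{d-2}\big)\le e^{-x}.$$

*The same holds for $\Delta_n'$.*

**Theorem 2.** *Let $d\ge3$. There is $c=c(d)>0$ such that, for all large $n$, every coupling satisfies*

$$\mathbb P\big(\Delta_n\le c(\log n)^{d-1}\big)\le d/n.$$

*The same holds for $\Delta_n'$.*

Take $x=2\log n$ in Theorem 1. On the exceptional event, use Cauchy–Schwarz and the trivial bounds $\|\Delta_n\|_2,\|\Delta_n'\|_2\le Cn$. Together with Theorem 2, this gives

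$$\inf_{\text{couplings}}\mathbb E\Delta_n\ \asymp\ \inf_{\text{couplings}}\mathbb E\Delta_n'\ \asymp\ (\log n)^{d-1}\qquad(d\ge3).$$

Theorem 1 extends to all axis-parallel boxes by inclusion–exclusion, and to all product distributions by the quantile transform. Its coupling depends on both $n$ and $x$. For $d=2$ the optimal order remains between $\log n$ and Castelle's $(\log n)^{3/2}$.

### Method

We do not use the dyadic quantile construction. We treat one coordinate as time, as Nikolov [Ni] does for the discrepancy of boxes, and sweep a Poisson process from left to right. Behind the sweep, the process is replaced by a noise with the same first three moments and a Gaussian component (compare [Zh]). As in Sakhanenko's work [Sa], Gaussian noise already produced smooths the terms still to be replaced. A second stage removes the remaining Poisson part.

Gaussian integration by parts turns this interpolation into a flow with an explicit velocity, in the spirit of [LNP, Bo]. The main work is to estimate that velocity. Theorem 2 follows from a counting argument and the recent solution of the small ball problem for the Brownian sheet.

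We use the inequalities of Bernstein and Anderson, the Gaussian tail of the supremum of a Brownian sheet, and the following three results.

**(A) Superposition principle** [AGS, Theorem 8.2.1]. Let $(\mu_\sigma)_{0\le\sigma\le T}$ be a weakly continuous family of probability measures on $\mathbb R^N$. Suppose that $\partial_\sigma\mu_\sigma+\operatorname{div}(\mathbf v_\sigma\mu_\sigma)=0$ in the sense of distributions, where $\mathbf v$ is Borel and $\iint|\mathbf v_\sigma|^2d\mu_\sigma d\sigma<\infty$. Then there is a random absolutely continuous path $\eta$ with $\eta_\sigma\sim\mu_\sigma$ for all $\sigma$, and $\dot\eta_\sigma=\mathbf v_\sigma(\eta_\sigma)$ for a.e. $\sigma$.

**(B) Hypercontractivity** [Ja, Theorem 5.10]. If $I$ belongs to the $m$-th Wiener chaos and $p\ge2$, then $\|I\|_p\le p^{m/2}\|I\|_2$.

**(C) Small balls** ([NU] and [BNU, Theorem 1.1]; another proof is in [We]). For the Brownian sheet $W$ on $[0,1]^d$, $d\ge2$, there is $c_0>0$ such that, for all small $\varepsilon$,

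$$\mathbb P(\|W\|_\infty\le\varepsilon)\le\exp\big(-c_0\,\varepsilon^{-2}\log^{2d-1}(1/\varepsilon)\big).$$

Result (C) is used only for Theorem 2.

Throughout, $k=d-1\ge2$. Constants $c,C$ depend only on $d$ and may change from line to line. An event is *negligible* if its probability is at most $n^Ce^{-x}$.

## 2. The Poisson process and its smoothing

We work on $\mathbb R\times[0,1)^k$ with Lebesgue measure, and write its points as $(s,y)$. For $z=(b,v)\in[0,\infty)\times[0,1]^k$, let $a_z$ be the indicator of $[0,b]\times[0,v)$. Let $X$ be a compensated Poisson random measure of rate one, and $W$ a white noise. Sections 2–4 prove the following.

**Proposition 3.** *Let $n=2^L$ and $1\le L\le x\le n$. There is a coupling of $X$ and $W$ such that, outside a negligible event,*

$$\sup_{z\in[0,n]\times[0,1]^k}|X(a_z)-W(a_z)|\le CxL^{k-1}.$$

It suffices to consider the grid $\mathcal Z=\{0,\dots,n\}\times\{0,\frac1n,\dots,1\}^k$. Indeed, as $z$ ranges over a grid cell, $a_z$ varies only on a set of measure at most $k+1$. The increment of $W(a_z)$ from the lower corner is a sum of $2^d-1$ Brownian sheets on boxes of volume at most one. So, outside a negligible event, $X(a_z)$ and $W(a_z)$ oscillate on every cell by at most $Cx$ and $C\sqrt x$ respectively.

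### Haar functions

On $[0,1)$, the Haar function of level $0$ is the constant $1$. Those of level $j\ge1$ equal $+1$ and $-1$ on the two halves of a dyadic interval of length $2^{1-j}$, and vanish elsewhere.

A tensor product of $k$ such functions has a *shape* $\mathbf j\in\{0,\dots,L\}^k$, its vector of levels. We write $|\cdot|$ for the $\ell^1$ norm of integer vectors. The supports of the functions of shape $\mathbf j$ partition $[0,1)^k$ into boxes of equal volume $\lambda_{\mathbf j}$, and

$$2^{-|\mathbf j|}\le\lambda_{\mathbf j}\le2^{k-|\mathbf j|},\qquad \lambda_{\mathbf j}/\lambda_{\mathbf i}\le2^{|\mathbf i-\mathbf j|}.$$

Let $G_{\mathbf j}(y,y')=\sum_h h(y)h(y')$, summed over the Haar functions of shape $\mathbf j$. Then $|G_{\mathbf j}(y,y')|=1$ if $y,y'$ lie in the same box of this partition, and $G_{\mathbf j}(y,y')=0$ otherwise.

For $z=(b,v)\in\mathcal Z$, multiplying the one-dimensional Haar expansions gives

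$$\mathbf 1_{[0,v)}=\sum_{\mathbf j}c_{\mathbf j}h_{\mathbf j},\qquad|c_{\mathbf j}|\le1.$$

Here $h_{\mathbf j}$ is the function of shape $\mathbf j$ whose support $J_{\mathbf j}$ contains the point $(\min(v_i,1-1/n))_{i\le k}$.

### Spreading a point into the past

Put $t_0=AxL^{k-2}$. The constant $A=A(d)\ge1$ will be fixed in Section 4.2, and the constants used to choose it do not depend on $A$. For $\theta\ge0$, define

$$t_{\mathbf j}(\theta)=\max\big(t_0,\,2^{\theta-|\mathbf j|/8}\big),\qquad\tau_{\mathbf j}(\theta)=t_{\mathbf j}(\theta)/\lambda_{\mathbf j},$$

$$w^\theta_{s,y}(s',y')=\sum_{\mathbf j}\frac{\mathbf 1_{[s-\tau_{\mathbf j}(\theta),\,s]}(s')}{t_{\mathbf j}(\theta)}\,G_{\mathbf j}(y,y').$$

Thus $w^\theta_{s,y}$ spreads each Haar component of a unit mass at $(s,y)$ over a window of earlier times. By orthogonality,

$$a_z^\theta(s,y):=\langle a_z,w^\theta_{s,y}\rangle=\sum_{\mathbf j}c_{\mathbf j}h_{\mathbf j}(y)\,\psi(s,\tau_{\mathbf j}(\theta)),\qquad \psi(s,\tau)=\frac{|[s-\tau,s]\cap[0,b]|}{\tau}.\tag{1}$$

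In particular, $a_z^\theta\to0$ as $\theta\to\infty$. Write $\bar a_z=a_z^0$. This function vanishes unless $0\le s\le S:=n+t_0n^k$.

**Lemma 4.** *For $z\in\mathcal Z$ and $f=a_z-\bar a_z$, each of $|X(f)|$ and $|W(f)|$ exceeds $CLt_0$ with probability at most $2e^{-x}$.*

*Proof.* By (1), $|f|\le F_0+F_b$, where

$$F_\beta=\sum_{\mathbf j}\mathbf 1_{R_{\mathbf j}},\qquad R_{\mathbf j}=[\beta,\beta+\tau_{\mathbf j}(0)]\times J_{\mathbf j}.$$

Each $R_{\mathbf j}$ has volume $t_0$. Let $(s,y)$ be uniform in $R_{\mathbf j}$, and let $\mathbf j+\mathbf r$ be the coordinatewise largest shape with $y\in J_{\mathbf j+\mathbf r}$. Put $r_0=\log_2(\tau_{\mathbf j}(0)/(s-\beta))$ and $r=r_0+|\mathbf r|$. The variables $r_0,\dots,r_k$ are independent, and $\mathbb P(r_i\ge l)\le2^{1-l}$. Hence $\mathbb E2^{r/2}\le C$.

If $(s,y)\in R_{\mathbf i}$, then $\mathbf i=\mathbf j+\mathbf r-\mathbf l$ with $\mathbf l\ge0$. Also $\tau_{\mathbf i}(0)\ge2^{-r_0}\tau_{\mathbf j}(0)$, which forces $|\mathbf l|\le r+k$. So $F_\beta(s,y)\le C\min(1+r,L)^k$. For $m\ge2$ this gives

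$$F_\beta^{m-1}\le C^mL^{(k-1)(m-2)}(1+r)^{k+m-2},$$

and therefore

$$\int F_\beta^m=\sum_{\mathbf j}\int_{R_{\mathbf j}}F_\beta^{m-1}\le C^m\,m!\;t_0L^k\,L^{(k-1)(m-2)}.$$

For $\alpha=\pm cL^{1-k}$ with $c$ small, we get

$$\log\mathbb Ee^{\alpha X(f)}\le\sum_{m\ge2}\frac{|\alpha|^m}{m!}\int|f|^m\le Ct_0L^{2-k}.$$

The same bound holds for $W(f)$. Since $t_0L^{2-k}\ge x$, Markov's inequality finishes the proof. ∎

## 3. The coupling

### 3.1 An interpolation

Let $W_1,W_2,W_3$ be white noises, and let $X^{(\mu)}$ be a compensated Poisson measure of rate $\mu$. These are independent of each other and of $X$. We define random vectors $Z_\sigma\in\mathbb R^{\mathcal Z}$ in two stages. For $0\le\sigma\le S$, put

$$Z_\sigma(z)=W_1(a_z-\bar a_z)+\big(2^{-1/2}W_2+2X^{(1/8)}\big)(\bar a_z\mathbf 1_{\{s\le\sigma\}})+X(\bar a_z\mathbf 1_{\{s>\sigma\}}).$$

For $\sigma=S+\rho$ with $0\le\rho\le1$, put

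$$Z_\sigma(z)=W_1(a_z-\bar a_z)+\big(2^{-1/2}W_2+(\rho/2)^{1/2}W_3+2X^{((1-\rho)/8)}\big)(\bar a_z).$$

With the white noise $W=(W_2+W_3)/\sqrt2$, the endpoints satisfy

$$Z_0(z)-X(a_z)=(W_1-X)(a_z-\bar a_z),\qquad Z_{S+1}(z)-W(a_z)=(W_1-W)(a_z-\bar a_z).\tag{2}$$

Fix $\xi\in\mathbb R^{\mathcal Z}$. Write $a=\sum_z\xi_za_z$, and define $\bar a$ and $a^\theta$ in the same way. Put

$$\chi_\sigma=\mathbb Ee^{i\xi\cdot Z_\sigma},\qquad P_m(s)=\int\frac{(i\bar a(s,y))^{m+1}}{(m+1)!}\,dy.$$

Per unit volume, the cumulant of order $m+1\ge2$ is $1$ for $X$ and $2^{m-2}$ for $2X^{(1/8)}$. The covariance is constant along the whole interpolation, and the third cumulants are constant during the first stage. Thus

$$\frac{\partial_\sigma\chi_\sigma}{\chi_\sigma}=\begin{cases}\displaystyle\sum_{m\ge3}(2^{m-2}-1)P_m(\sigma),&\sigma<S,\\[3mm] \displaystyle-\sum_{m\ge2}2^{m-2}\int_0^SP_m(s)\,ds,&\sigma>S.\end{cases}\tag{3}$$

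### 3.2 Its velocity

Let $V=W_1+\sqrt2\,W_2$. Define the normalised Wick powers $H_m(w)$ by

$$\sum_{m\ge0}\alpha^mH_m(w)=\exp\big(\alpha V(w)-\tfrac32\alpha^2\|w\|_2^2\big).$$

Then $H_m(w)$ lies in the $m$-th chaos. For any centred $N$ jointly Gaussian with $V$, comparing coefficients gives

$$\mathbb E[H_m(w)H_m(w')]=\frac{(3\langle w,w'\rangle)^m}{m!},\qquad \mathbb E[H_m(w)e^{iN}]=\frac{(i\,\mathbb E[V(w)N])^m}{m!}\,\mathbb Ee^{iN}.\tag{4}$$

For $m\ge2$ and $0\le s\le S$, put

$$u_{m,s}(z)=-\int_0^\infty\!\!\int\partial_\theta a_z^\theta(s,y)\,H_m(w^\theta_{s,y})\,dy\,d\theta.$$

We have $|\partial_\theta a_z^\theta|\le(L+1)^k$ and $\|w_{s,y}^\theta\|_2^2=\sum_{\mathbf j}1/t_{\mathbf j}(\theta)\le n^C2^{-\theta}$. So $\|u_{m,s}(z)\|_2\le n^{Cm}/\sqrt{m!}$. This justifies the interchanges of sums, integrals and expectations below.

Let $s\le\min(\sigma,S)$. The function $w=w^\theta_{s,y}$ is supported at times at most $s$. The covariance of $V(w)$ with the Gaussian part of $\xi\cdot Z_\sigma$ is therefore

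$$\langle a-\bar a,w\rangle+\langle\bar a,w\rangle=a^\theta(s,y).$$

The Poisson parts are independent of the white noises, so (4) gives

$$\mathbb E\big[i\xi\cdot u_{m,s}\;e^{i\xi\cdot Z_\sigma}\big]=-\chi_\sigma\int\!\!\int_0^\infty\partial_\theta\frac{(ia^\theta(s,y))^{m+1}}{(m+1)!}\,d\theta\,dy=\chi_\sigma P_m(s).$$

Define

$$u_\sigma=\begin{cases}\displaystyle\sum_{m\ge3}(2^{m-2}-1)u_{m,\sigma},&\sigma<S,\\[3mm] \displaystyle-\sum_{m\ge2}2^{m-2}\int_0^Su_{m,s}\,ds,&\sigma>S.\end{cases}\tag{5}$$

By (3), $\partial_\sigma\chi_\sigma=\mathbb E[i\xi\cdot u_\sigma\,e^{i\xi\cdot Z_\sigma}]$. Fourier inversion gives

$$\frac d{d\sigma}\mathbb E\varphi(Z_\sigma)=\mathbb E[\nabla\varphi(Z_\sigma)\cdot u_\sigma]\qquad(\varphi\in C_c^\infty,\ \sigma\ne S).$$

The laws of $Z_\sigma$ are weakly continuous in $\sigma$, and $\sup_\sigma\mathbb E|u_\sigma|^2<\infty$. So (A) applies, with a Borel field satisfying $\mathbf v_\sigma(Z_\sigma)=\mathbb E[u_\sigma\mid Z_\sigma]$ for a.e. $\sigma$. It provides a random path $\eta$ with $\eta_\sigma\sim Z_\sigma$ and

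$$\eta_{S+1}-\eta_0=\int_0^{S+1}\mathbf v_\sigma(\eta_\sigma)\,d\sigma.\tag{6}$$

### 3.3 Reduction to two estimates

Let $M=\lceil2^kxL^{k-2}\rceil$. Then

$$\max\big(x,(L+1)^{k-1}\big)\le M\le Ct_0/A.$$

For a real random variable $Y$ and a number $\gamma>0$, write

$$Y\prec\gamma\qquad\text{if}\qquad\mathbb E(|Y|-\gamma)_+\le\gamma\,Me^{-x}.$$

This relation depends only on the law of $Y$. It is homogeneous and is preserved when $\gamma$ increases. By convexity, it is preserved when $Y$ is replaced by a conditional expectation. Such relations can also be summed and integrated, without any independence. Finally, $Y\prec\gamma$ implies $\mathbb P(|Y|>2\gamma)\le Me^{-x}$.

**Proposition 5.** *For a suitable $A=A(d)$ and every $z\in\mathcal Z$:*

*(a) There is a function $\gamma_z>0$ with $\int_0^S\gamma_z\le CLt_0$ such that $u_{m,s}(z)\prec4^{-m}\gamma_z(s)$ for all $m\ge3$ and $s\in[0,S]$.*

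*(b) $\int_0^Su_{2,s}(z)\,ds\prec C\big(\sqrt{xL^{k+1}}+x\big)$.*

*Proof of Proposition 3.* Since $L\le x$ and $k\ge2$, we have $\sqrt{xL^{k+1}}\le xL^{k/2}\le Lt_0$. So (5), (6) and Proposition 5 give

$$\eta_{S+1}(z)-\eta_0(z)\prec CLt_0.$$

Using regular conditional distributions, attach $X$ to $\eta_0$ and $W$ to $\eta_{S+1}$ with the joint laws in (2). Lemma 4 and a union bound over $\mathcal Z$ show that $\max_z|X(a_z)-W(a_z)|\le CLt_0$ outside a negligible event. Finally, $Lt_0=AxL^{k-1}$. ∎

## 4. Proof of Proposition 5

Fix $z=(b,v)$. Let $\beta(s)=0$ for $0\le s<b$, and $\beta(s)=b$ for $s\ge b$. By (1),

$$u_{m,s}(z)=\sum_{\mathbf j}\int_0^\infty g_{\mathbf j}(s,\theta)\int h_{\mathbf j}(y)H_m(w^\theta_{s,y})\,dy\;d\theta,\tag{7}$$

where $g_{\mathbf j}=-c_{\mathbf j}\,\partial_\theta\psi(s,\tau_{\mathbf j}(\theta))$. Almost everywhere, $\tau\,\partial_\tau\psi=\mathbf 1_{[0,b]}(s-\tau)-\psi$. Hence $|g_{\mathbf j}|\le1$, and

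$$g_{\mathbf j}(s,\theta)=0\quad\text{unless}\quad t_{\mathbf j}(\theta)>t_0\ \text{ and }\ \tau_{\mathbf j}(\theta)\ge s-\beta(s).\tag{8}$$

### 4.1 Three lemmas

The first lemma allows us to treat the terms of (7) as independent, at the cost of increasing their variances.

Let $\mathcal H$ be the space of square integrable functions $\sum_hf_h(s')h(y')$, where $h$ ranges over the Haar functions of all our shapes. A *weight* is a measurable function $\pi(s',\mathbf i)$ of time and shape that is positive almost everywhere. It acts on $\mathcal H$ by multiplying $f_h(s')$ by $\pi(s',\mathbf i)$ when $h$ has shape $\mathbf i$.

**Lemma 6 (decoupling).** *Let $\pi_1,\dots,\pi_N$ be weights with $\sum_l\pi_l\le1$. One can realise $V$ on $\mathcal H$ together with mutually independent copies $V_1,\dots,V_N$ whose Wick powers $H^{(l)}_m$ satisfy*

$$\mathbb E\big[H_m^{(l)}(\pi_l^{-1/2}w)\,\big|\,V\big]=H_m(w)\qquad\text{whenever }\pi_l^{-1/2}w\in\mathcal H.$$

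*Proof.* Put $\pi_0=1-\sum_{l\ge1}\pi_l$. Take independent copies $V_0,\dots,V_N$ and set $V(f)=\sum_{l\ge0}V_l(\pi_l^{1/2}f)$. This field has the required covariance. The Gaussian variable $V_l(\pi_l^{-1/2}w)-V(w)$ is uncorrelated with every $V(f)$, hence independent of $V$. Now take conditional expectations in the generating function of the Wick powers. ∎

**Lemma 7 (variance).** *Let $m\ge2$. Fix $s,\theta,\mathbf j$ with $t:=t_{\mathbf j}(\theta)>t_0$. Suppose that a weight $\pi$ satisfies*

$$\frac1{\tau_{\mathbf i}(\theta)}\int_{s-\tau_{\mathbf i}(\theta)}^s\frac{ds'}{\pi(s',\mathbf i)}\le C\,2^{|\mathbf i-\mathbf j|/(16m)}\qquad\text{for all shapes }\mathbf i.\tag{9}$$

*Then, with $q_m=(m\wedge L)^k/(mt_0)$,*

$$\Big\|\int h_{\mathbf j}(y)H_m(\pi^{-1/2}w^\theta_{s,y})\,dy\Big\|_2\le\lambda_{\mathbf j}\,(t_0/t)^{(m\wedge3)/2}\,(Cq_m)^{m/2}.$$

*Proof.* Let $y,y'$ be independent and uniform in $J_{\mathbf j}$. By (4) and (9), the square of the left side is at most $\lambda_{\mathbf j}^2\,C^m\,\mathbb E[Q^m]/m!$, where

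$$Q=\sum_{\mathbf i}|G_{\mathbf i}(y,y')|\,\frac{2^{|\mathbf i-\mathbf j|/(16m)}}{t_{\mathbf i}(\theta)}.$$

We count the boxes containing both points; a similar count appears in [BNU, §2.1]. Let $\mathbf j+\mathbf r$ be the largest shape for which $y,y'$ lie in the same box, and put $r=|\mathbf r|$. Then $r\le kL$. The geometric tails used in Lemma 4 give $\mathbb E2^{3r/4}\le C$.

The nonzero terms of $Q$ have $\mathbf i=\mathbf j+\mathbf r-\mathbf l$ with $\mathbf l\ge0$. For them, $t_{\mathbf i}(\theta)=\max(t_0,\,t2^{(|\mathbf l|-r)/8})$. Put

$$\nu=(|\mathbf l|-r)_+,\qquad\kappa=\min(1/t_0,\ 2^{r/8}/t).$$

Since $t>t_0$, we have $1/t_{\mathbf i}(\theta)\le\kappa2^{-\nu/8}$. Also $|\mathbf i-\mathbf j|\le2r+\nu$. Hence

$$Q\le\kappa\,2^{r/(8m)}\sum_{\mathbf l\ge0}2^{-\nu/16}\le C\kappa\,2^{r/(8m)}(1+r)^k.$$

Use the second bound on $\kappa$ for $m\wedge3$ factors and the first bound for the others. This gives

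$$Q^m\le C^m\,t_0^{-m}\,(t_0/t)^{m\wedge3}\,2^{r/2}(1+r)^{km}.$$

For $0\le r\le kL$, we have $(1+r)^{km}2^{-r/4}\le C^m(m\wedge L)^{km}$. Take expectations and use $m!\ge(m/e)^m$. ∎

**Lemma 8 (tails).** *Let $I_1,\dots,I_N$ be independent elements of the $m$-th chaos, with $\|I_l\|_2\le1$.*

*(i) If $m\ge3$ and $N\le M$, then $\sum_lI_l\prec C^mM\max(1,x/m)^{m/2-1}$.*

*(ii) If $m=2$, then $\sum_lI_l\prec C(\sqrt{xN}+x)$.*

*Proof.* (i) If $m>x$, then $\mathbb E|\sum I_l|\le M\le e^mM\cdot e^{-x}$, which suffices.

Let $m\le x$. For $\lambda\ge0$, apply (B) and Markov's inequality with $p=2+\lambda/m$:

$$\mathbb P\big(|I_l|>e^m(2+\lambda/m)^{m/2}\big)\le e^{-\lambda}.$$

We may therefore assume that $|I_l|\le e^m(2+\zeta_l/m)^{m/2}$, where $\zeta_1,\dots,\zeta_M$ are independent standard exponential variables. The event

$$\Big\{\max_l\zeta_l\le2x,\quad\sum_l\zeta_l\le6M\Big\}$$

fails with probability at most $Me^{-2x}+(2e^{-3})^M\le(M+1)e^{-2x}$. On this event,

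$$\sum_l|I_l|\le e^m(4x/m)^{m/2-1}\sum_l(2+\zeta_l)\le8Me^m(4x/m)^{m/2-1}=:\gamma.$$

By Cauchy–Schwarz, the complement contributes at most $M\sqrt{M+1}\,e^{-x}\le\gamma Me^{-x}$ to $\mathbb E\sum_l|I_l|$.

(ii) The $I_l$ are centred, and $\|I_l\|_p\le p$ by (B). For $\gamma=C(\sqrt{xN}+x)$, Bernstein's inequality gives $\mathbb P(|\sum I_l|>\lambda\gamma)\le2e^{-\lambda x}$ for all $\lambda\ge1$. Integrate over $\lambda$. ∎

### 4.2 Proof of (a)

Fix $m\ge3$ and $s$, and put $\omega=s-\beta(s)$. Divide the shapes into classes according to the value $j=|\mathbf j|$ and the residue of $\mathbf j$ in $(\mathbb Z/m\mathbb Z)^k$. Each class has at most $(L+1)^{k-1}\le M$ members.

Within one class, use the weights

$$\pi_{\mathbf j}(s',\mathbf i)=c\,2^{-|\mathbf i-\mathbf j|/(16m)}.$$

Their sum is at most $c\,(2\sum_{l\ge0}2^{-l/16})^k$. This is at most one for a constant $c$ independent of $m$. The weights also satisfy (9).

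By Lemma 6, the contribution of the class to (7) is a conditional expectation of a sum of at most $M$ independent elements of the $m$-th chaos. By (8), only values of $\theta$ with

$$t_{\mathbf j}(\theta)=2^{\theta-j/8}\ge\max(t_0,\,2^{-j}\omega)$$

contribute. Integrating the bound of Lemma 7 over these values shows that each independent summand has $L^2$ norm at most

$$(Cq_m)^{m/2}\,\Phi_j(\omega),\qquad\Phi_j(\omega):=2^{-j}\min\big(1,(2^jt_0/\omega)^{3/2}\big).$$

We have $(m\wedge L)^k\le m^2L^{k-2}$ and $(m\wedge L)^k\le mxL^{k-2}$. Together with $M\le Ct_0/A$, this gives

$$q_m\max(1,x/m)\le1/A,\qquad q_mM\le Cm^{k-1}/A.$$

By Lemma 8(i), the contribution of the class is therefore $\prec(C/A)^{m/2}\Phi_j(\omega)$.

Sum over the $m^k$ residues and over $j$, and fix $A$ large enough. We obtain

$$u_{m,s}(z)\prec4^{-m}\gamma_z(s),\qquad\gamma_z(s)=\sum_{j=0}^{kL}\Phi_j(s-\beta(s)).$$

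Since $\int_0^\infty\Phi_j=3t_0$, we have $\int_0^S\gamma_z\le6(kL+1)t_0$. ∎

### 4.3 Proof of (b)

Here we decouple time scales as well as shapes. As $A$ is now fixed, $S\le n^C$.

It suffices to treat, for each $\beta\in\{0,b\}$, the part of the integral where $\beta(s)=\beta$. Using (7), write this part as $\sum_{\mathbf j}\sum_{\ell\ge0}Q_{\mathbf j,\ell}$, where $Q_{\mathbf j,\ell}$ is the contribution of the shape $\mathbf j$ and the range $2^\ell\le\tau_{\mathbf j}(\theta)<2^{\ell+1}$.

By (8), the integrand of $Q_{\mathbf j,\ell}$ vanishes unless $0\le s-\beta\le2^{\ell+1}$ and $\theta$ lies in an interval of length at most one. For $m=2$, the bound of Lemma 7 is $C/\tau_{\mathbf j}(\theta)\le C2^{-\ell}$.

Taking $\pi=1$ gives $\|Q_{\mathbf j,\ell}\|_2\le CS2^{-\ell}$. So, for a suitable $\ell_0\le CL$, the sum of all terms with $\ell>\ell_0$ has $L^2$ norm at most one. By Lemma 8(ii) with $N=1$, this sum is $\prec Cx$.

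For $\ell\le\ell_0$, put $\epsilon=1/96$ and

$$\pi_{\mathbf j,\ell}(s',\mathbf i)=c\,2^{-\epsilon|\mathbf i-\mathbf j|}\min\Big(\frac{|s'-\beta|}{2^\ell},\frac{2^\ell}{|s'-\beta|}\Big)^{\epsilon}.$$

For small $c$, the sum of these weights over $(\mathbf j,\ell)$ is at most one.

We check (9) on the support of the integrand of $Q_{\mathbf j,\ell}$. Write $\tau'=\tau_{\mathbf i}(\theta)$. The definitions give

$$|\log_2(\tau'/2^\ell)|\le2|\mathbf i-\mathbf j|+1.$$

The average of $(2^\ell/|s'-\beta|)^\epsilon$ over any interval of length $\tau'$ is at most $C(2^\ell/\tau')^\epsilon$. On $[s-\tau',s]$ we also have $|s'-\beta|/2^\ell\le2+\tau'/2^\ell$. Hence the left side of (9) is at most

$$C2^{3\epsilon|\mathbf i-\mathbf j|}=C2^{|\mathbf i-\mathbf j|/32},$$

as required for $m=2$.

By Lemmas 6 and 7, $\sum_{\mathbf j}\sum_{\ell\le\ell_0}Q_{\mathbf j,\ell}$ is a conditional expectation of a sum of at most $CL^{k+1}$ independent elements of the second chaos. Each has $L^2$ norm at most $2^{\ell+1}\cdot C2^{-\ell}\le C$. Lemma 8(ii) gives (b). ∎

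## 5. Proof of Theorem 1

Choose $L$ with $4n\le2^L<8n$, let $x\ge L$, and put $R=xL^{k-1}$. It suffices to construct couplings with error $O(R)$ outside a negligible event. Replacing $x$ by a large constant multiple of itself then gives the theorem.

Let $c_1>0$ be a small constant. If $R\ge c_1n$, any coupling works: the empirical processes are bounded by $n$, and the Gaussian ones by $C\sqrt{nx}$ outside a negligible event. So assume $R<c_1n$.

Apply Proposition 3 with $2^L$ in place of $n$. Write $X(s,v)$ and $W(s,v)$ for the values at $a_{(s,v)}$, and let $\mathbf e=(1,\dots,1)$. Put

$$B(s)=W(s,\mathbf e),\qquad W^\circ(s,v)=W(s,v)-\operatorname{vol}(v)B(s).$$

Then $B$ is a Brownian motion and $W^\circ$ is a Kiefer process independent of $B$.

List the Poisson points with positive time as $(T_i,Y_i)$, where $0=T_0<T_1<T_2<\cdots$. Set

$$T=T_{n+1},\qquad T^*=\sup\{s:s+B(s)=n\}.$$

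Each of $T,T^*$ exceeds $2n$ with probability at most $Ce^{-cn}$. Outside a negligible event, we therefore have $T,T^*\le2n$ and

$$|X(s,v)-W(s,v)|\le CR,\qquad|W(s,v)-W(s',v)|\le C\sqrt{x(1+|s-s'|)}\tag{10}$$

for all $s,s'\in[0,2n]$ and all $v$. The second bound follows from a union bound over the grid and the oscillation bound of Section 2. It implies

$$|s+B(s)-s'-B(s')|=O(R)\ \Longrightarrow\ |s-s'|+\sup_v|W(s,v)-W(s',v)|=O(R).\tag{11}$$

All estimates below hold outside a negligible event. The distributional identities are exact.

### The empirical process

In random order, the points $(T_i/T,Y_i)$, $1\le i\le n$, form an independent uniform sample. Since $T+X(T,\mathbf e)=n+1$, its empirical process satisfies

$$\mathcal E_n(t,v)=X(tT,v)-t\operatorname{vol}(v)X(T,\mathbf e)+O(1).$$

By (10) and (11), $|T-T^*|=O(R)$. Hence $\mathcal E_n=\sqrt{T^*}\,D+O(R)$ uniformly, where

$$D(t,v)=\frac{W^\circ(tT^*,v)}{\sqrt{T^*}}+\operatorname{vol}(v)\,\frac{B(tT^*)-tB(T^*)}{\sqrt{T^*}}.$$

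We claim that $D$ is a pinned Brownian sheet. Conditionally on $B$, its first term is a Kiefer process.

For the second term, consider the Brownian motion $\hat B(r)=rB(1/r)$. Then $\rho=1/T^*$ is the first time at which $\hat B(r)=nr-1$. By the strong Markov property and scaling,

$$B'(r)=\rho^{-1/2}\big(\hat B(\rho+\rho r)-\hat B(\rho)\big)$$

is a Brownian motion. The last fraction in $D$ equals $tB'(1/t-1)$, which is a Brownian bridge. The two terms of $D$ are independent, and adding their covariances proves the claim.

Finally, $|T^*-n|=|B(T^*)|\le C\sqrt{xn}$ and $\|D\|_\infty\le C\sqrt x$. So $|\sqrt{T^*}-\sqrt n|\,\|D\|_\infty\le Cx$, and $\Delta_n=O(R)$.

### The sequential process

Let $\phi(r)=\inf\{s\ge0:s+B(s)=r\}$. This function is strictly increasing and depends only on $B$, with $\phi(0)=0$ and $\phi(n)\le T^*$. Apply (10) and (11) at the times $T_{\lfloor r\rfloor}$ and $\phi(r)$. Uniformly for $r\le n$, this gives

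$$\sum_{i\le r}\big(\mathbf 1\{Y_i\le v\}-\operatorname{vol}(v)\big)=W^\circ(\phi(r),v)+O(R).\tag{12}$$

By (10), we also have

$$|\phi(r')-\phi(r)-(r'-r)|\le C\sqrt{x(r'-r)}\qquad(r+x\le r'\le n).\tag{13}$$

It remains to remove the time change. Bisect $[0,n]$ repeatedly until the intervals have length between $C_2x$ and $2C_2x$. Here $C_2$ is a large constant, chosen before $c_1$. Call the resulting endpoints *nodes*.

For an interval $I=[r,r']$, write $\phi(I)=[\phi(r),\phi(r')]$. For each bisected interval $I$, with halves $I_-$ and $I_+$, put $p=|\phi(I_-)|$, $q=|\phi(I_+)|$ and

$$e_I^\phi=\sqrt{\frac{pq}{p+q}}\Big(\frac{\mathbf 1_{\phi(I_-)}}p-\frac{\mathbf 1_{\phi(I_+)}}q\Big).$$

Together with $e_\emptyset^\phi=\mathbf 1_{[0,\phi(n)]}/\sqrt{\phi(n)}$, these form an orthonormal basis of the step functions on the time-changed partition. Let $e_I$ be the same functions for the identity time change, and let $\mathcal U$ be the isometry $e_I\mapsto e_I^\phi$.

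For a node $r$, define

$$K(r,v)=\int(\mathcal U\mathbf 1_{[0,r]})(s)\,W^\circ(ds,v).$$

Conditionally on $B$, this has the law of a Kiefer process at the nodes. Extend it to a Kiefer process on $[0,n]$.

We compare the coefficients $\langle\mathbf 1_{[0,r]},e_I\rangle$ and $\langle\mathbf 1_{[0,\phi(r)]},e_I^\phi\rangle$. For $I=\emptyset$, they differ by $O(\sqrt x)$, by (13). For other $I$, both vanish unless $r$ is interior to $I$, which happens for at most $L$ intervals. In that case the second coefficient is

$$\sqrt{\frac{pq}{p+q}}\,\min\Big(\frac\alpha p,\frac{p+q-\alpha}q\Big),\qquad\alpha=\phi(r)-\phi(\min I).$$

This expression is $C|I|^{-1/2}$-Lipschitz on the region $p,q\in[|I|/4,|I|]$, $0\le\alpha\le p+q$. By (13), each of $p,q,\alpha$ is within $C\sqrt{x|I|}\le|I|/4$ of its value for the identity time change. So the coefficients again differ by $O(\sqrt x)$, and

$$\|\mathcal U\mathbf 1_{[0,r]}-\mathbf 1_{[0,\phi(r)]}\|_2\le C\sqrt{xL}.$$

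Conditionally on $B$, the field $K(r,\cdot)-W^\circ(\phi(r),\cdot)$ is this norm times a pinned Brownian sheet. Outside a negligible event, it is therefore $O(x\sqrt L)=O(R)$ at every node. Between consecutive nodes, both $K$ and the left side of (12) vary by $O(x)$. Thus $\Delta_n'=O(R)$. ∎

## 6. Proof of Theorem 2

Let $G$ be either $D$ or the rescaled field $K(nt,v)/\sqrt n$ on $[0,1]^d$. Adding an independent field $G'$ turns $G$ into a Brownian sheet. In the first case $G'(z)=N\operatorname{vol}(z)$, with $N$ standard normal. In the second case $G'(t,v)=B(t)\operatorname{vol}(v)$, with $B$ a Brownian motion.

In both cases, $\mathbb P(\|G'\|_\infty\le\varepsilon)\ge e^{-C/\varepsilon^2}$ for small $\varepsilon$. Moreover,

$$\mathbb P(\|G\|_\infty\le\varepsilon)\,\mathbb P(\|G'\|_\infty\le\varepsilon)\le\mathbb P(\|G+G'\|_\infty\le2\varepsilon).$$

So (C) holds for $G$ with some constant $c_2>0$. Apply Anderson's inequality on finite sets increasing to a dense set. For every deterministic function $f$ and all small $\varepsilon$, we obtain

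$$\mathbb P(\|G-f\|_\infty\le\varepsilon)\le\exp\big(-c_2\,\varepsilon^{-2}\log^{2d-1}(1/\varepsilon)\big).\tag{14}$$

Round every coordinate of every sample point down to a multiple of $n^{-3}$. With probability at least $1-d/(2n)$, no two points have the same rounded value in any coordinate. On this event, rounding changes the unnormalised empirical process, sequential or not, by at most $d$ in the uniform norm.

The rounded process takes at most $n^{3dn}$ possible values. For any coupling and any $\delta\ge d$, a union bound gives

$$\mathbb P(\Delta_n\le\delta)\le\frac d{2n}+n^{3dn}\sup_f\mathbb P\big(\|G-f\|_\infty\le2\delta/\sqrt n\big),$$

and likewise for $\Delta_n'$.

Take $\delta=c(\log n)^{d-1}$. For large $n$, (14) bounds the supremum by

$$\exp\Big(-\frac{c_2}{4\cdot3^{2d-1}c^2}\,n\log n\Big).$$

This is at most $n^{-4dn}$ when $c$ is small enough. The total probability is then at most $d/n$. ∎

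## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

[Be] J. Beck, Lower bounds on the approximation of the multivariate empirical process, *Z. Wahrsch. Verw. Gebiete* 70 (1985).

[BNU] D. Bilyk, S. Neumayer, T. Ullrich, The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$, arXiv:2611.09495.

[Bo] T. Bonis, Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem, *Probab. Theory Related Fields* 178 (2020).

[Ca] N. Castelle, Improvement of two Hungarian bivariate theorems, arXiv:0906.3952.

[CL] N. Castelle, F. Laurent-Bonvalot, Strong approximations of bivariate uniform empirical processes, *Ann. Inst. H. Poincaré Probab. Statist.* 34 (1998).

[CMU] M. D. Cattaneo, R. P. Masini, W. G. Underwood, Higher-order Yurinskii coupling, arXiv:2611.41795.

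[DMR] J. Dedecker, F. Merlevède, E. Rio, Strong approximation of the empirical distribution function for absolutely regular sequences in $\mathbb R^d$, *Electron. J. Probab.* 19 (2014), no. 9.

[Ja] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[KMT] J. Komlós, P. Major, G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. I, *Z. Wahrsch. Verw. Gebiete* 32 (1975).

[LNP] M. Ledoux, I. Nourdin, G. Peccati, Stein's method, logarithmic Sobolev and transport inequalities, *Geom. Funct. Anal.* 25 (2015).

[Ma] P. Massart, Strong approximation for multivariate empirical and related processes, via KMT constructions, *Ann. Probab.* 17 (1989).

[Ni] A. Nikolov, Tighter bounds for the discrepancy of boxes and polytopes, *Mathematika* 63 (2017).

[NU] S. Neumayer, T. Ullrich, Metric entropy, Kolmogorov widths and Brownian-sheet small deviations, preprint, Zenodo, 2026.

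[Ri] E. Rio, Local invariance principles and their application to density estimation, *Probab. Theory Related Fields* 98 (1994).

[Sa] A. I. Sakhanenko, Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed, *Trudy Inst. Mat.* (Novosibirsk) 3 (1984).

[Tu] G. Tusnády, A remark on the approximation of the sample DF in the multidimensional case, *Period. Math. Hungar.* 8 (1977).

[We] N. Wengiel, Resolving Tusnády's problem, arXiv:2611.06998.

[Zh] M. Zhilova, Nonclassical Berry–Esseen inequalities and accuracy of the bootstrap, *Ann. Statist.* 48 (2020).
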